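\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\lat}[1]{\langle #1\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Which K3 Surfaces Cover an Enriques Category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
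We classify the Enriques categories which are covered by a twisted K3
surface with an invariant stability condition. They form exactly 88
families, Nikulin's 75 and 13 noncommutative ones, and they satisfy a
global Torelli theorem. A K3 surface covers one of them if and only if
it has a line bundle of degree $2(x^2+y^2)$ with $x$ and $y$ coprime.
\end{abstract}
\maketitle


\section{Introduction}

Let $X$ be a complex projective K3 surface and $\alpha\in\Br(X)$. We write
$\cD=D^b(X,\alpha)$ for the derived category of $\alpha$-twisted sheaves and
$H$ for its Mukai lattice \cite{HS}. This is an even unimodular lattice of
signature $(4,20)$ with a Hodge structure of K3 type. For a sublattice
$L\subset H$ we put $L_\alg=L\cap H^{1,1}$. The hyperbolic plane is $U$, the
lattices $D_4$ and $E_8$ are negative definite, and a \emph{root} is a vector
of square $-2$.

By Keum's criterion \cite{Keum,Ohashi}, $X$ covers an Enriques surface exactly
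when its transcendental lattice $T_X$ embeds primitively in
$U\oplus U(2)\oplus E_8(2)$ with no root in the complement. Sert\"oz
\cite{Sertoz} made this explicit for singular K3 surfaces, and Brandhorst,
Sonel and Veniani \cite{BSV} treated all Picard numbers. Enriques involutions
form one of Nikulin's 75 families of antisymplectic involutions \cite{N2}.

An \emph{Enriques category} \cite{BP,PPZ} is a smooth proper enhanced
triangulated category $\cC$ with a $\Zz/2$-action whose generator $\tau$ is
nontrivial and for which $\tau[2]$ is a Serre functor. Examples are the derived
categories of Enriques surfaces, and the Kuznetsov components of quartic double
solids, of Gushel--Mukai threefolds and of Verra threefolds. The \emph{cover}
of $\cC$ is the equivariant category $\cC^{\Zz/2}$, and it has a covering
involution $\Phi$. We call $\cC$ an \emph{Enriques quotient} of $(X,\alpha)$ if
its cover is $D^b(X,\alpha)$ and $\Phi$ fixes a Bridgeland stability condition.
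The last requirement replaces the existence of an invariant ample class. By
Smith theory it is automatic if the stability manifold is contractible; see
\cite{FLL,Ouchi} for the state of that conjecture.

Let $M$ and $N$ be the invariant and anti-invariant lattices of $\Phi$ in $H$.
They have signatures $(2,r)$ and $(2,20-r)$, and $M^*/M\cong(\Zz/2)^a$. Put
$\delta=0$ if every vector of $M^*$ has integral square, and $\delta=1$
otherwise. We call $(r,a,\delta)$ the \emph{type} of $\cC$, and $N$ with its
Hodge structure the \emph{period lattice}. If $\Phi$ comes from an involution
of $X$, the type is Nikulin's triple.

In general there is no fixed locus to work with. Moreover an autoequivalence of
order two need not generate a $\Zz/2$-action, so a lattice involution may fail
to have a quotient. The classification is as follows.

\begin{theorem}\label{thm:main}
{\bf I } Exactly $88$ types of Enriques quotients occur. They are Nikulin's
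$75$ types and the following $13$:
\[
\begin{array}{lll}
(r,r+2,1), & M=\lat{2}^{2}\oplus\lat{-2}^{r}, & 0\leq r\leq 10,\\
(2,4,0),   & M=U(2)^2, & \\
(6,6,0),   & M=U(2)^2\oplus D_4. &
\end{array}
\]
{\bf II } Two Enriques quotients are equivalent if and only if their period
lattices are Hodge isometric. \\
{\bf III } For each of the $88$ types, a Hodge structure of K3 type on $N$ is
the period lattice of an Enriques quotient if and only if $N_\alg$ has no root
and $M\oplus N_\alg$ has a nonzero isotropic vector. The second condition
always holds when $r\geq1$. \\
{\bf IV } Two Enriques quotients are deformation equivalent if and only if they
have the same type.
\end{theorem}

Deformations are defined in Section~\ref{sec:def}. For $r\geq 1$ the quotients
of a given type correspond to the points of an irreducible quasi-projective
variety of dimension $20-r$. Those of Nikulin's types are the derived
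categories of orbifolds $[X'/j]$, with $j$ an antisymplectic involution of a K3
surface $X'$. Those of type $(10,12,1)$ are twisted derived categories of
Enriques surfaces.

Twelve of Nikulin's types have no partner in his list under the mirror map
$(r,a,\delta)\mapsto(20-r,a,\delta)$ of Borcea and Voisin
\cite{Borcea,Voisin}. The other twelve new types are exactly the missing
partners, so the list of 88 is symmetric. Lattice theory allows one more type,
$(10,12,0)$. We show that it is realized by autoequivalences of order two, but
never by a $\Zz/2$-action.

The question in the title now has a short answer. For the type $(10,10,0)$ the
first statement below is Keum's criterion.

\begin{corollary}\label{cor:which}
Let $X$ be a projective K3 surface, and take $\alpha$ trivial. \\
{\bf a } $X$ has an Enriques quotient of a given one of the $88$ types if and
only if $T_X$ embeds primitively in the lattice $N$ of that type with no root
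in the complement. It has finitely many Enriques quotients up to
equivalence. \\
{\bf b } $X$ has an Enriques quotient if and only if it has a line bundle $L$
with $L^2=2(x^2+y^2)$ and $\gcd(x,y)=1$.
\end{corollary}

The closest earlier work is that of Bayer and Perry \cite{BP}. They introduced
the passage to the cover and its lattice $N$, and the obstruction theory that
we use. They also proved that the Kuznetsov components of quartic double solids
and Gushel--Mukai threefolds are deformation equivalent. These have type
$(0,2,1)$; the cover of a very general Gushel--Mukai threefold is not a twisted
K3 surface, and so lies outside Theorem~\ref{thm:main}. Torelli theorems for
particular families are in \cite{AW,BP,HT,JM}, and Fan and Lai \cite{FL}
classified the involutions of $D^b(X)$ in Picard number one. Our
Lemma~\ref{lem:lift} adapts Huybrechts's treatment of symplectic
autoequivalences \cite{Huy}. Two-elementary sublattices of the Mukai lattice,
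and involutions of twisted K3 surfaces, were used for hyperk\"ahler manifolds
in \cite{CCC,CKKM}.


\section{Invariants of an Enriques Quotient}\label{sec:inv}

We first explain why the type and the period lattice depend only on $\cC$, and
list the types which lattice theory allows. Every equivalence between twisted
K3 surfaces is a Fourier--Mukai transform and induces a Hodge isometry
\cite{CS,HS}.

If $\Zz/2$ acts on $\cD$, the Serre functor of $\cD^{\Zz/2}$ is $[2]$ twisted
by the character of the action on $\HH_2(\cD)=H^{2,0}$, see \cite{BO} and
\cite[\S\S5--6]{P2}. By Elagin's duality \cite{Elagin}, the Enriques categories
with cover $\cD$ are therefore the categories $\cC=\cD^{\Zz/2}$ for which the
generator $\Phi$ is \emph{antisymplectic}, that is, acts by $-1$ on $H^{2,0}$.
Such a $\Phi$ changes the sign of the Serre traces
$\tr_A\colon\Ext^2(A,A)\to\Cc$.

A Serre functor acts trivially on Hochschild cohomology, so $\HH^*(\cC)$ is a
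summand of $\HH^*(\cD)$ by \cite{P1}. Hence $\cC$ is connected in the sense of
\cite{BP}. By \cite[Lemma 4.9]{BP}, two such categories are equivalent if and
only if their covers are equivariantly equivalent. So $M$ and $N$ are
invariants of $\cC$.

The central charge of an invariant stability condition spans a positive plane
in $M_\Rr$, see (S1) below, and $H^{2,0}$ gives a positive plane in $N_\Rr$.
This accounts for the signatures. Both lattices are 2-elementary, because they
are the eigenlattices of an involution $\iota$ of a unimodular lattice.

\begin{lemma}\label{lem:types}
The involutions of $H$ whose invariant lattice $M$ has signature $(2,r)$ have
$89$ types: those of Theorem~\ref{thm:main}, and $(10,12,0)$, for which
$M=U(2)^2\oplus E_8(2)$. Moreover:
\begin{enumerate}
\item The type determines $M$ and $N$, and $O(M)$ surjects onto the orthogonal
group of the discriminant form of $M$.
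\item $M$ contains $\lat{2}^2$ or $U(2)^2$. It contains a vector of square $2$,
except for the types $(2,4,0)$ and $(10,12,0)$. It is isotropic if $r\geq1$.
\item Each of $M$ and $N$ has an isometry which is trivial on the discriminant
group and reverses the orientation of positive planes.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem 3.6.2]{N1}, an even 2-elementary lattice of signature
$(t_+,t_-)$ and invariants $a,\delta$ exists if and only if three conditions
hold:
\begin{itemize}
\item $a\leq t_++t_-$;
\item if $a=t_++t_-$ and $\delta=0$, then $t_+-t_-\equiv0\pmod 8$;
\item there is a 2-elementary discriminant form with invariants $a,\delta$ and
signature $t_+-t_-$ modulo $8$. It is then unique.
\end{itemize}
A type occurs when both $M$ and $N$ exist. Nikulin's 75 types are those for
which $N$ and a lattice $S$ of signature $(1,r-1)$, with the same $a$ and
$\delta$, exist. Then $M=U\oplus S$.

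The third condition is the same for $M$, $N$ and $S$, and it forces
$a\equiv r\pmod 2$. If $M$ exists and $S$ does not, then either $a=r+2$, or
else $a=r$, $\delta=0$ and $r\not\equiv2\pmod 8$. Also $a\leq22-r$, and
$\delta=0$ implies $r\equiv2\pmod4$. The first alternative gives $r\leq10$,
with $r=2$ or $10$ if $\delta=0$. The second gives $r=6$. In these 14 cases $M$
is the lattice we have displayed, and $N$ satisfies the three conditions.

For indefinite lattices (1) is \cite[Theorems 3.6.2 and 3.6.3]{N1}. The only
definite one is $\lat2^2$, for which it is clear.

In Nikulin's list, $S$ has a summand $\lat2$, $U$ or $U(2)$, so it has a vector
of square $2$ or $4$. As $U\supset\lat2\oplus\lat{-2}$, the lattice $U\oplus S$
contains $\lat2^2$. The rest of (2) is read from the list.

For (3) take the reflection in a vector of square $2$, or else $-1$ on a
summand $U(2)$. This applies to $N$ too, since $N$ is the invariant lattice of
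$-\iota$.
\end{proof}

There is one more invariant. Let $\Phi$ be an autoequivalence of $\cD$ with an
isomorphism $\theta\colon\Phi^2\to\id$. Then
\[ \Phi\theta=\varepsilon\cdot\theta\Phi\colon\ \Phi^3\to\Phi \]
for a sign $\varepsilon$ which does not depend on $\theta$. This sign is the
obstruction class in $H^3(\Zz/2,\Cc^*)=\Zz/2$. By \cite[\S3]{BP}, $\Phi$
generates a $\Zz/2$-action on the enhanced category if and only if
$\varepsilon=1$. The action is then unique, as $H^2(\Zz/2,\Cc^*)=0$. We recall
the usual way of checking that $\varepsilon=1$.

\begin{lemma}\label{lem:simple}
If $\Phi E\cong E$ for an object $E$ with $\operatorname{End}(E)=\Cc$, then
$\varepsilon=1$.
\end{lemma}
\begin{proof}
Scale an isomorphism $\varphi\colon E\to\Phi E$ so that
$\theta_E\circ\Phi\varphi\circ\varphi=\id$. Apply $\Phi$, compose with
$\varphi$, and use the naturality of $\theta$:
\[
\varphi=\Phi\theta_E\circ\Phi^2\varphi\circ\Phi\varphi\circ\varphi
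=\varepsilon\,\varphi\circ\theta_E\circ\Phi\varphi\circ\varphi
=\varepsilon\varphi. \qedhere
\]
\end{proof}


\section{Two Lemmas on Stability Conditions}\label{sec:stab}

The first lemma lifts Hodge isometries to equivalences, and it yields {\bf II}.
The second describes the strictly semistable objects of an invariant class.

Stability conditions are numerical and have the support property. We view a
central charge as a vector $Z\in H_\alg\otimes\Cc$. Let $\cP_0^+$ be the set of
those $Z$ which are orthogonal to no root of $H_\alg$, and whose real and
imaginary parts span a positive plane with the standard orientation. The
hyperplanes removed here form a locally finite family. We use the following
facts.

\smallskip
(S1) The distinguished component $\Stab^\dagger$ of the stability manifold is a
covering space of $\cP_0^+$ \cite{Bri,HMS}. Every other component is its image
under an autoequivalence which is trivial on $H$ \cite[Theorem 1.3]{Ouchi}.
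After conjugating $\Phi$, we may therefore assume that it fixes a point of
$\Stab^\dagger$.

(S2) A stability condition is \emph{geometric} if the sheaves $\cO_x$ are stable
of one phase. They are then the only stable objects of class $(0,0,1)$ and that
phase. Geometric stability conditions form an open subset of $\Stab^\dagger$,
and each is determined by $Z$ up to an even shift. If $Z$ is scaled to have
rank $1$, then the $H^2$-component of $\operatorname{Im}Z$ is ample
\cite{Bri,HMS}.

(S3) Let $v\in H_\alg$ be primitive with $v^2\geq0$, and let
$\sigma\in\Stab^\dagger$. The semistable objects of class $v$ and a fixed phase
have a proper good moduli space $\cM_\sigma(v)$ \cite[Proposition 3.2]{Ouchi}.
Off a locally finite set of walls all of them are stable, and then
$\cM_\sigma(v)$ is a projective hyperk\"ahler manifold of dimension $v^2+2$.
If moreover $v^2=0$, it is a K3 surface $X'$ with
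$H^2(X',\Zz)=v^\perp/\Zz v$. The universal family then gives an equivalence
$D^b(X',\alpha')\cong\cD$ under which $\sigma$ is geometric \cite{BM1,BM2}.

\begin{lemma}\label{lem:lift}
For $i=1,2$ let $\sigma_i\in\Stab^\dagger(X_i,\alpha_i)$ have central charge
$Z_i$. Let $g\colon H_1\to H_2$ be a Hodge isometry with $gZ_1=Z_2$. Up to
isomorphism there is a unique equivalence which induces $g$ and takes
$\sigma_1$ to $\sigma_2$.
\end{lemma}
\begin{proof}
Move $\sigma_1$ along a path, and move $\sigma_2$ so that $gZ_1=Z_2$ stays
true. By (S1) this is possible, and by uniqueness of path lifting it does not
change the problem. So we may assume that $\sigma_1$ is geometric and that
$\sigma_2$ lies on no wall for $g(0,0,1)$. By (S3) we may then replace
$(X_2,\alpha_2)$ so that $\sigma_2$ is geometric and $g$ fixes $(0,0,1)$.

Now $g$ induces a Hodge isometry $H^2(X_1,\Zz)\to H^2(X_2,\Zz)$. By (S2) it
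takes an ample class to an ample class, so it comes from an isomorphism, which
we use to identify $X_1$ with $X_2$. Then $g=\exp(\ell)$ for some
$\ell\in H^2(X_1,\Zz)$. As $g$ is a Hodge isometry, the $B$-fields satisfy
$B_1+\ell-B_2\in NS(X_1)_\Qq$. Hence $\alpha_1=\alpha_2$, and $g$ is induced by
tensoring with a twisted line bundle. This functor takes $\sigma_1$ to a
geometric stability condition with central charge $Z_2$, which is $\sigma_2$ up
to an even shift.

An autoequivalence which is trivial on $H_1$ and fixes $\sigma_1$ permutes the
$\cO_x$. It is therefore an automorphism followed by a line bundle twist. Both
are trivial, since their composite is trivial on $H_1$. This gives uniqueness.
\end{proof}

Call an involution $\iota$ of $H$ \emph{admissible} if $M$ has signature
$(2,r)$, if $H^{2,0}\subset N_\Cc$, and if $N_\alg$ has no root. Note that
$N_\alg$ is then negative definite. The involution of an Enriques quotient is
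admissible, because a root of $N_\alg$ would be orthogonal to the invariant
central charge.

If $\iota$ is admissible, no root of $H_\alg$ is orthogonal to all of $M$. So
$\cP_0^+\cap M_\Cc$ is the complement of a locally finite union of complex
hyperplanes in a connected open set. It is nonempty and connected.

\begin{corollary}\label{cor:inv}
Every admissible involution is induced by an autoequivalence $\Phi$ with
$\Phi^2\cong\id$ which fixes a point of $\Stab^\dagger$. Two such pairs
$(\cD,\Phi)$ and $(\cD',\Phi')$ are equivalent if $N$ and $N'$ are Hodge
isometric.
\end{corollary}
\begin{proof}
Choose $\sigma$ over a point of $\cP_0^+\cap M_\Cc$. Lemma~\ref{lem:lift} gives
a lift $\Phi$ of $\iota$ which fixes $\sigma$, and $\Phi^2\cong\id$ by
uniqueness.

By Lemma~\ref{lem:types}(1), a Hodge isometry $N\to N'$ extends to a Hodge
isometry $g\colon H\to H'$ with $g\iota=\iota'g$. By
Lemma~\ref{lem:types}(3) we can arrange that $gZ\in\cP_0^+\cap M'_\Cc$. Join
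$Z'$ to $gZ$ inside this set, and lift the path starting from the
$\Phi'$-invariant point $\sigma'$. By uniqueness of path lifting, $\Phi'$ fixes
the whole lift. So we may assume that $gZ=Z'$. Let $\Psi$ be the equivalence
given by Lemma~\ref{lem:lift}. Then $\Psi\Phi\Psi^{-1}$ and $\Phi'$ both induce
$\iota'$ and fix $\sigma'$, so they are isomorphic.
\end{proof}

A $\Zz/2$-action is determined by its generator, so this proves {\bf II}.

For {\bf I} and {\bf III} we need the sign of the autoequivalence $\Phi$ of
Corollary~\ref{cor:inv}. The next two sections establish the following.

\begin{theorem}\label{thm:sign}
We have $\varepsilon=-1$ if the type is $(10,12,0)$, and $\varepsilon=1$
otherwise.
\end{theorem}

We move the invariant point $\sigma$ so that $Z$ is very general in $M_\Cc$.
Then $Z$ takes any two independent vectors of $M$ to complex numbers which are
independent over $\Rr$. Even so, $\sigma$ may lie on walls.

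\begin{lemma}\label{lem:factors}
Let $v\in M$ be primitive. A strictly $\sigma$-semistable object of class $v$
has exactly two stable factors. Their classes are
\[ u=\tfrac12(v+n),\qquad \iota u=\tfrac12(v-n),\qquad 0\neq n\in N_\alg. \]
\end{lemma}
\begin{proof}
Let $u_i$ be the classes of the stable factors. The vector $u_i+\iota u_i$ lies
in $M$, and its central charge $2Z(u_i)$ is a positive multiple of $Z(v)$.
Hence $u_i+\iota u_i=k_iv$ with $k_i$ a positive integer. Summing gives
$\sum k_i=2$. So there are two factors, and $u_2=v-u_1=\iota u_1$. Finally
$n=u_1-\iota u_1$ is nonzero because $v$ is primitive.
\end{proof}


\section{The case when $M$ has no vector of square $2$}\label{sec:hard}

Let $v\in M$ be a primitive isotropic vector. Then $\iota$ acts on
$v^\perp/\Zz v$. If $\iota x=x+kv$, then $\iota^2=\id$ forces $k=0$. So the
invariant lattice in $v^\perp/\Zz v$ is
\begin{equation}\label{eq:S}
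(M\cap v^\perp)/\Zz v,
\end{equation}
which has rank $r$.

\subsection{The type $(10,12,0)$}\label{sec:bad}
\mbox{} \\
Here $M\cong N\cong U(2)^2\oplus E_8(2)$, and every square in $M$ is divisible
by $4$. The overlattice $H$ of $M\oplus N$ identifies $M/2M$ with $N/2N$: the
classes of $v$ and $n$ correspond when $\frac12(v+n)\in H$. The lattice
$N_\alg$ has rank at most $10$, so it gives a proper subspace of $M/2M$. The
primitive isotropic vectors generate $M$. We choose such a vector $v$ outside
that subspace.

By Lemma~\ref{lem:factors} every semistable object of class $v$ is stable. By
(S3) we may assume that $X=\cM_\sigma(v)$ and that $\sigma$ is geometric. Then
$\Phi$ permutes the $\cO_x$. So it is the pullback by an involution $j$ of $X$,
followed by tensoring with a twisted line bundle. The invariant lattice
(\ref{eq:S}) of $j$ is $U(2)\oplus E_8(2)$. By \cite[Theorem 4.2.2]{N2}, $j$
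has no fixed point, and $Y=X/j$ is an Enriques surface.

Suppose that $\varepsilon=1$. The $\Zz/2$-action is then a descent datum along
$X\to Y$ for the stack of $\alpha$-twisted sheaves. Hence the equivariant
sheaves are the $\beta$-twisted sheaves on $Y$, for some
$\beta\in\Br(Y)=\Zz/2$. A locally free $\beta$-twisted sheaf $G$ pulls back to
a $\Phi$-invariant sheaf $E$. Then $v(E)\in M$ and
\begin{equation}\label{eq:chi}
v(E)^2=-\chi(E,E)=-2\chi(Y,\mathcal{E}nd\,G).
\end{equation}
We find a sheaf $G$ for which $\chi(Y,\mathcal{E}nd\,G)$ is odd.

If $\beta$ is trivial, take $G=\cO_Y$. Otherwise $G$ can be taken of rank $2$,
since period equals index on a surface \cite{dJ}. The projective bundle of $G$
has a class $w_2\in H^2(Y,\Zz/2)$ which lifts $\beta$. The Riemann--Roch
theorem, the congruence $p_1\equiv w_2^2$ for $SO(3)$-bundles, and Wu's formula
give
\[
\chi(Y,\mathcal{E}nd\,G)=4-c_2(\mathcal{E}nd\,G)\equiv w_2^2
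= w_2\cdot K_Y \pmod 2 .
\]
The space $H^2(Y,\Zz/2)$ has dimension $12$. The reductions of the classes in
$H^2(Y,\Zz)=\operatorname{Pic}(Y)=\Zz^{10}\oplus\Zz/2$ form a hyperplane in it.
This hyperplane is orthogonal to the nonzero class $K_Y$, so it equals
$K_Y^\perp$. It does not contain $w_2$, because $\beta$ is nontrivial. Thus
$w_2\cdot K_Y=1$.

In both cases (\ref{eq:chi}) gives a vector of $M$ whose square is $2$ modulo
$4$. This is impossible, so $\varepsilon=-1$.

\subsection{The type $(2,4,0)$}
\mbox{} \\
Let $v\in M$ be any primitive isotropic vector. Put $\cM=\cM_\sigma(v)$, and
let $\cM^s$ be its stable locus. We show that $\Phi$ has a fixed point in
$\cM^s$.

By Lemma~\ref{lem:factors}, a point outside $\cM^s$ is represented by
$A\oplus A'$, where $A$ and $A'$ are stable of classes $\frac12(v\pm n)$. These
classes have square $n^2/4<0$. So $A$ and $A'$ are spherical, $n^2=-8$, and
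\[ \dim\Ext^1(A,A')=v(A)\cdot v(A')=2. \]
A stable spherical object is determined by its class and its phase. Hence there
is only a finite number $k$ of such points, and $\Phi A\cong A'$. In particular
$\Phi$ fixes these $k$ points.

Take $\sigma'$ near $\sigma$ and on no wall, and let $X'=\cM_{\sigma'}(v)$. The
natural morphism $X'\to\cM$ is an isomorphism over $\cM^s$. Its fibre over
$A\oplus A'$ consists of the nonsplit extensions whose subobject is the factor
of smaller $\sigma'$-phase. These form a projective line. So $\cM$ is
homeomorphic to the K3 surface $X'$ with $k$ disjoint rational curves
contracted. The curves are exceptional, so their squares are negative.
Therefore $\cM$ has Betti numbers $1,0,22-k,0,1$, and $H^2(\cM,\Qq)$ maps
isomorphically onto the image of $H^2(X',\Qq)$ in $H^2(\cM^s,\Qq)$.

The map $v^\perp/\Zz v\to H^2(\cM^s,\Qq)$ is Mukai's homomorphism. It is
defined by the universal family, so it commutes with $\Phi$. By (\ref{eq:S}),
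the eigenvalue $1$ of $\Phi$ on $H^2(\cM,\Qq)$ has multiplicity at most $2$.
The Lefschetz formula gives
\[ e(\cM^\Phi)\leq 2+2-(20-k)=k-16. \]
So $\cM^\Phi$ does not consist of the $k$ points alone. Hence $\Phi$ fixes a
stable object, and $\varepsilon=1$ by Lemma~\ref{lem:simple}.


\section{The other cases}\label{sec:other}

In the remaining $87$ types there is a vector $v\in M$ with $v^2=2$.

\subsection{Every semistable object of class $v$ is stable}
\mbox{} \\
By (S3), $\Phi$ acts on the hyperk\"ahler fourfold $\cM_\sigma(v)$. It
multiplies the symplectic form by a sign $\lambda$, so its holomorphic
Lefschetz number is $1+\lambda+\lambda^2\neq0$. Hence it has a fixed point, and
$\varepsilon=1$ by Lemma~\ref{lem:simple}.

\subsection{Some object of class $v$ is strictly semistable}
\mbox{} \\
Let $A$ be one of its stable factors, and let $u$ be the class of $A$. By
Lemma~\ref{lem:factors} we have $2=(u+\iota u)^2$. So
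\[ \chi(A,\Phi A)=-u\cdot\iota u=u^2-1 \]
is odd. Serre duality and $\Phi^2\cong\id$ show that $\Ext^i(A,\Phi A)$ and
$\Ext^{2-i}(A,\Phi A)$ have equal dimension. It follows that $\Ext^1(A,\Phi A)$
has odd dimension.

On this space the bilinear form
\[ b(f,g)=\tr_A(\theta_A\circ\Phi g\circ f) \]
is nondegenerate by Serre duality. We use in turn the graded symmetry of the
trace, the naturality of $\theta$, the definition of $\varepsilon$, and the
fact that $\Phi$ is antisymplectic:
\begin{align*}
b(f,g)&=-\tr_{\Phi A}(f\circ\theta_A\circ\Phi g)\\
      &=-\tr_{\Phi A}(\theta_{\Phi A}\circ\Phi^2f\circ\Phi g)\\
      &=-\varepsilon\tr_{\Phi A}\bigl(\Phi(\theta_A\circ\Phi f\circ g)\bigr)\\
      &=\varepsilon\, b(g,f).
\end{align*}
A space of odd dimension has no nondegenerate alternating form, so
$\varepsilon=1$. This proves Theorem~\ref{thm:sign}.

\subsection{The periods which occur}\label{sec:periods}
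\mbox{} \\
The conditions in {\bf III} are necessary, since $\iota$ is admissible and
$(0,0,1)\in H_\alg$. Conversely assume them, glue $M$ and $N$ to the unimodular
lattice $H$, and give $M$ the Hodge type $(1,1)$.

Choose a primitive isotropic $v\in H_\alg$, and coordinates on $H$ in which
$v=(0,0,1)$. The period has the form $(0,\omega,\lambda)$. By surjectivity of
the period map, $\omega$ is the period of a K3 surface $X$. This surface is
projective, because $M\cap v^\perp$ has a vector of positive square. Choose
$(k,l,m)\in H_\alg$ with $k>0$, and put $B=l/k$. Then $\lambda=B\cdot\omega$,
so $H$ is the Mukai lattice of $X$ twisted by $B$. Corollary~\ref{cor:inv} and
Theorem~\ref{thm:sign} now give an Enriques quotient with period lattice $N$.

This proves {\bf III}.

The conditions can be met in each of the 88 types. For $r\geq1$ take a period
with $N_\alg=0$. For $r=0$ take one with $N_\alg=\lat{-4}$, and note that
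$\lat2^2\oplus\lat{-4}$ is isotropic. No other type occurs, by
Lemma~\ref{lem:types} and Theorem~\ref{thm:sign}.

This proves {\bf I}.

We also justify the two descriptions given after Theorem~\ref{thm:main}. For
one of Nikulin's types, every period without roots comes from a K3 surface $X'$
with an antisymplectic involution $j$ \cite{N2}. By {\bf II} the quotient with
this period is $D^b([X'/j])$.

For the type $(10,12,1)$ write
\[ M\cong N\cong\lat2\oplus\lat{-2}\oplus U(2)\oplus E_8(2), \]
and let $v$ be the sum of the first two generators. It is a characteristic
vector of the unimodular lattice $M(\frac12)$. If $\frac12(v+n)\in H$, then $n$
is characteristic in $N(\frac12)$, so $n^2\equiv0\pmod{16}$. A strictly
semistable object of class $v$ would need $n^2=-8$, so there is none. The
lattice (\ref{eq:S}) is $U(2)\oplus E_8(2)$. As in Section~\ref{sec:bad} we get
$\cC\cong D^b(Y,\beta)$ with $Y$ an Enriques surface. The class $\beta$ is
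nontrivial, since $D^b(Y)$ has type $(10,10,0)$.


\section{Deformations}\label{sec:def}

A \emph{family} of Enriques quotients over a connected variety $V$ consists of
a smooth projective family $\cX\to V$ of K3 surfaces, a class
$\alpha\in\Br(\cX)$, and a $V$-linear $\Zz/2$-action on
$D_{\rm perf}(\cX,\alpha)$ which defines an Enriques quotient on each closed
fibre. The equivariant category is then smooth and proper over $V$, and these
quotients are its fibres \cite[\S3]{BP}. Deformation equivalence is the
equivalence relation generated by such families. The type is constant in a
family, because $\iota$ is locally constant.

For the converse we use stability conditions over a base \cite{BLMNPS}, through
the following facts.

\smallskip
(R1) The geometric stability conditions with central charge $\exp(B+ith)$,
where $h$ is relatively ample and $t\gg0$, form a stability condition over $V$
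\cite[Theorem 1.3]{BLMNPS}. That theorem is stated for untwisted sheaves. Its
proof rests on openness, boundedness, Langton's theorem and the Bogomolov
inequality for slope stability, and these hold for twisted sheaves
\cite{Lieblich}; compare \cite[\S30]{BLMNPS}. We need the twisted form only to
deform quotients whose cover is twisted.

(R2) A stability condition over $V$ can be deformed along any path of central
charges on which the support property holds uniformly
\cite[Theorem 22.2]{BLMNPS}.

(R3) Its relative moduli spaces are proper over $V$
\cite[Theorem 21.24]{BLMNPS}. A relative moduli space of simple objects without
negative self-extensions, whose class stays Hodge, is smooth over $V$
\cite[Theorem 1.4]{P2}.

\smallskip
Fix one of the 88 types, with $M,N\subset H$, and let $\Omega$ be one component
of the period domain of $N$. By Lemma~\ref{lem:types}(3), every quotient of
this type has a period $p\in\Omega$. We denote the quotient by $\cC_p$, and the
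corresponding lattice $H_\alg$ by $H_p$.

\begin{lemma}\label{lem:family}
Let $p$ be the period of an Enriques quotient. Let $\Lambda\subset H_p$ be a
primitive sublattice which contains $M$, a primitive isotropic vector $v$, and
a vector $h\in v^\perp$ with $h^2>0$. Assume that no root of $H_p$ is
orthogonal to both $v$ and $h$. Then $p$ has a dense open neighbourhood $W$ in
$\Omega\cap\Lambda^\perp$ such that all $\cC_q$ with $q\in W$ are fibres of one
family.
\end{lemma}
\begin{proof}
\emph{The surfaces.} As in Section~\ref{sec:periods}, realize $p$ by a twisted
K3 surface $(X_0,\alpha_0)$ with $v=(0,0,1)$ and $B=l/k$, where
$(k,l,m)\in\Lambda$. By the assumption on roots we may take the image of $h$ to
be ample. Let $\cX\to V$ be a family through $X_0$ which is \'etale over the
moduli stack of K3 surfaces polarized by $(\Lambda\cap v^\perp)/\Zz v$. We
replace $V$ by a connected \'etale neighbourhood of $0$ whenever necessary.

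The class of $l$ modulo $k$ extends to $H^2(\cX,\mu_k)$ and defines $\alpha$.
In the local system of Mukai lattices, $\Lambda$ is a constant lattice of Hodge
classes. Hence $\iota$ is a flat Hodge involution. The period map to an
arithmetic quotient of $\Omega\cap\Lambda^\perp$ is algebraic and open. So the
periods of the fibres fill a dense open set, however $V$ is shrunk.

\emph{The stability conditions.} For $X_0$ the set $\cP_0^+\cap\Lambda_\Cc$ is
connected, since it is a complement of complex hyperplanes as before. Choose in
it a path $\gamma\colon[0,2]\to\Lambda_\Cc$ with
\[
\gamma(0)\mbox{ as in (R1)},\qquad \gamma(1)\in M_\Cc,\qquad
\gamma(2-s)=\iota\gamma(s).
\]
A stable object on any fibre has a class $u$ with $u^2\geq-2$. The Hodge
classes orthogonal to $\Lambda$ form a negative definite lattice. So the
projection $x\in\Lambda^*$ of $u$ also satisfies $x^2\geq-2$.

Only finitely many $x\in\Lambda^*$ with $x^2\geq-2$ are orthogonal to some
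$\gamma(s)$. All the others satisfy $\|x\|\leq C\,|x\cdot\gamma(s)|$, with $C$
independent of $x$ and $s$, as in \cite[Lemma 8.1]{Bri}. A nonzero Hodge class
of square at least $-2$ which projects to one of the exceptional vectors is a
root. The fibres which have such a root lie over finitely many
Noether--Lefschetz divisors. These divisors miss $0$, and we remove them from
$V$. The support property is now uniform along $\gamma$. By (R1) and (R2) we
get stability conditions $\sigma(s)$ over $V$, for $0\leq s\leq2$, with
$\sigma(0)$ geometric.

\emph{The involution.} For a closed point $t\in V$, let $\Phi_t$ be the lift of
$\iota$ which fixes $\sigma_t(1)$. By Theorem~\ref{thm:sign} it defines an
Enriques quotient. Uniqueness of path lifting gives
$\Phi_t\sigma_t(0)=\sigma_t(2)$. So the $\sigma_t(2)$-semistable objects of
class $\iota v$ and the relevant phase are the $\Phi_t\cO_x$, and all of them
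are stable. By (R3) their relative moduli space $\cM\to V$ is a smooth proper
family of K3 surfaces.

The isomorphisms $X_t\to\cM_t$ given by $\Phi_t$ induce on $H^2$ the flat
isometry defined by $\iota$. An isomorphism of K3 surfaces is determined by its
action on $H^2$, so by the local Torelli theorem they vary holomorphically with
$t$. The algebraic space $\operatorname{Isom}_V(\cX,\cM)$ is unramified over
$V$. Hence, after shrinking $V$, they come from an isomorphism $\cX\cong\cM$.

The universal family now gives a $V$-linear equivalence
\[ \Psi\colon D_{\rm perf}(\cX,\alpha')\to D_{\rm perf}(\cX,\alpha) \]
for some $\alpha'$, with $\Psi_t\cO_x\cong\Phi_t\cO_x$. Thus
$\Phi_t^{-1}\Psi_t$ is tensoring with a twisted line bundle. Its class is flat
in $t$ and stays Hodge, so by (R3) the line bundle on $X_0$ extends over a
neighbourhood of $0$. After correcting $\Psi$ by it, we have $\alpha'=\alpha$
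and $\Psi_t\cong\Phi_t$ for all $t$.

The kernel of $\Psi^2$ is a line bundle on the diagonal which is trivial on
every fibre. So $\Psi^2\cong\id$ after shrinking $V$. The obstruction
$\varepsilon$ equals $1$ at every closed point, and by \cite[\S3]{BP} the
functor $\Psi$ generates a $\Zz/2$-action near $0$. By {\bf II} the fibres of
this family are the categories $\cC_q$.
\end{proof}

We connect two quotients of the same type by way of singular K3 surfaces. First
apply the lemma with $\Lambda=H_p$, taking for $v$ and $h$ the point class and
an ample class of the cover. Rational positive planes are dense in
$\Omega\cap\Lambda^\perp$. So $\cC_p$ deforms to some $\cC_q$ for which $H_q$
has rank $22$.

Now let $H_p$ and $H_q$ both have rank $22$, and put $\Lambda=H_p\cap H_q$.
This lattice contains $M$, and the complement of $M$ in it is negative
definite, so it is nondegenerate. Its rank is at least $20$, and its
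discriminant group needs at most $4$ generators. By
\cite[Corollary 1.13.5]{N1} we can write $\Lambda=U\oplus S$. Let $v\in U$ be
primitive and isotropic.

A root of $H_p$ or $H_q$ orthogonal to $v$ has the form $e+kv$, where $e$ is a
root orthogonal to $U$. It cannot be orthogonal to all of $S$, for then $e$
would be a root of $N_\alg$. These roots thus cut out a locally finite family
of hyperplanes in the positive cone of $S$. Choose $h\in S$ in that cone and on
none of the hyperplanes. Then Lemma~\ref{lem:family} applies to both $p$ and
$q$ with the same $\Lambda$. The two dense open subsets of
$\Omega\cap\Lambda^\perp$ meet, so $\cC_p$ and $\cC_q$ are deformation
equivalent.

This proves {\bf IV}, and with it Theorem~\ref{thm:main}.


\section{The untwisted covers}

It remains to prove Corollary~\ref{cor:which}. Here $H_\alg=U\oplus NS(X)$, and
the pairing is $(k,l,m)\cdot(k',l',m')=l\cdot l'-km'-k'm$.

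The condition in {\bf a} is necessary by {\bf III}. Conversely, take a
primitive embedding $T_X\subset N$ with no root in the complement, and glue $N$
to $M$. A primitive embedding of $T_X$ in the even unimodular lattice of
signature $(4,20)$ is unique up to isometry \cite[Theorem 1.14.4]{N1}. So the
result is the Mukai lattice of $X$, with an admissible involution.
Corollary~\ref{cor:inv} and Theorem~\ref{thm:sign} give the quotient.

Any period lattice of a quotient of $X$ is an overlattice of
$T_X\oplus N_\alg$, and $N_\alg$ is definite of bounded rank and determinant.
There are finitely many of these, so {\bf II} gives the finiteness.

This proves {\bf a}.

Suppose that $X$ has an Enriques quotient. By Lemma~\ref{lem:types}(2),
$H_\alg$ contains $\lat2^2$ or $U(2)^2$. In the first case some primitive
vector of $\lat2^2$ has rank zero. It has the form $(0,L,m)$, and
$L^2=2(x^2+y^2)$ with $x$ and $y$ coprime. In the second case the vectors of
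rank zero in $U(2)^2$ contain a copy of $U(2)$, because the complement of any
vector of $U^2$ contains $U$. This gives a line bundle with
$L^2=4=2(1^2+1^2)$.

Conversely let $L^2=2(x^2+y^2)$, and choose integers $z,w$ with $xw-yz=1$. The
vectors
\[ \bigl(0,\,L,\,-2(xz+yw)\bigr),\qquad \bigl(1,\,0,\,-(z^2+w^2)\bigr) \]
have the same Gram matrix as the basis $(x,y)$, $(z,w)$ of $\lat2^2$. So they
span a lattice $P\cong\lat2^2$ in $H_\alg$.

Consider the involutions of $H$ which are $1$ on $P$ and $-1$ on $T_X$. One of
them is minus the product of the reflections in an orthogonal basis of $P$.
Among them choose $\iota$ with $M$ of the largest rank. If $N_\alg$ had a root,
composing $\iota$ with the reflection in that root would raise the rank. So
$\iota$ is admissible. Since $M$ has a vector of square $2$, the type is not
$(10,12,0)$. Corollary~\ref{cor:inv} and Theorem~\ref{thm:sign} give an
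Enriques quotient of $X$.

This proves {\bf b}.


\end{document}
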